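\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\dbar{\bar\partial}
\newtheorem{thr}{Theorem}[section]
\newtheorem{df}[thr]{Definition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}
\begin{document}
\title[Inequivalent monotone symplectic forms]{Inequivalent monotone symplectic forms on a Fano fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.} On the smooth manifold underlying a Fano variety of complex dimension four, we construct infinitely many monotone symplectic forms, no two of which are deformation equivalent. They all have the cohomology class and the Chern classes of an anticanonical K\"ahler form. Products with projective spaces give such families in every higher dimension. The forms are obtained by braiding a symplectic curve in an elliptic $K3$ surface, and they are distinguished by Gromov-Witten invariants of genus two and three.

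\section{Introduction and statement of the result}

A basic problem of symplectic topology is to decide how many symplectic structures a closed manifold can carry. One expects the most rigidity from {\it monotone} forms, those with $[\omega]=c_{1}(\omega)$, which are the symplectic counterpart of Fano varieties. In real dimension $4$ they exist only on del Pezzo surfaces, where they are unique up to diffeomorphism, by work of Gromov, McDuff, Taubes and others (see \cite{Sa}). In any given dimension, the boundedness theorem of Koll\'ar, Miyaoka and Mori (\cite{KMM}) allows only finitely many monotone {\it K\"ahler} forms up to symplectomorphism, although one manifold can have several, as some flag manifolds do (see \cite{KT}).

Ruan (\cite{Ru}) obtained inequivalent forms in dimension $6$ by multiplying exotic $4$-manifolds by $S^{2}$, and elliptic surfaces yield infinite families in this way (\cite{RT2}, \cite{IP}). These families are detected by holomorphic tori on which $c_{1}$ vanishes, and such tori cannot exist in a monotone manifold. Reznikov (\cite{Re}) and Fine and Panov (\cite{FP}) found non-K\"ahler monotone manifolds, starting in dimension $12$; their fundamental groups are infinite, so they are not diffeomorphic to Fano varieties.

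To our knowledge, two questions remain open after this work. Is the number of monotone forms on a closed manifold finite, up to diffeomorphism? Is every monotone form on the manifold underlying a Fano variety K\"ahler? We will answer both in the negative.

Let $Z\subset\PP(1,1,1,1,2,3)$ be a smooth sextic hypersurface, i.e. a del Pezzo fourfold of degree one. Denote by $H$ the class of ${\mathcal O}_{Z}(1)$, so that $c_{1}(Z)=3H$ and $H^{4}=1$, and by $h$ the positive generator of $H^{2}(\PP^{1},\Z)$. Let $X\subset Z\times\PP^{1}$ be a smooth divisor of class $2H+h$. Then $c_{1}(X)=H+h$, so $X$ is Fano; its diffeomorphism type does not depend on the choices. Recall that two symplectic forms are {\it deformation equivalent} if a diffeomorphism carries one into the path component of the other in the space of symplectic forms.

\begin{thr} \label{main} For any $m\geq 0$, the smooth manifold $X\times\PP^{m}$ carries infinitely many symplectic forms which represent $c_{1}(X\times\PP^{m})$, have the same Chern classes as the complex structure, and are pairwise not deformation equivalent. In particular, all but finitely many of these monotone forms are not K\"ahler for any complex structure. \end{thr}

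Here is an outline of the proof. Its starting point is the method of Vidussi's paper \cite{V}. There, powers of a pure braid are inserted among circle-invariant symplectic tori in an elliptic surface, which changes neither symplecticity nor homology. The effect is read off from the basic classes of an associated $4$-manifold, through an integer that tends to infinity and whose definition requires no identification of cohomology groups. We braid in the same way the two components of a curve in an elliptic $K3$ surface. To end up with monotone manifolds we need this curve to be dual to a multiple of the symplectic form, and we obtain it from Auroux's disconnected hyperplane sections of $T^{4}$ (see \cite{Gi}). The double covers $S_{n}$ branched along the braided curves have basic classes whose differences become arbitrarily divisible. We embed $S_{n}$ in $Z$ and show that the blow-up $M_{n}$ of $Z$ along $S_{n}$ is monotone and diffeomorphic to $X$. Finally we recover the divisibility from the Gromov-Witten invariants of $M_{n}$.

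Several other ideas are borrowed. Double covers along braided curves are used in \cite{FS} and \cite{ADK}, and homologous nonisotopic symplectic $4$-manifolds in a $6$-manifold are constructed in \cite{Ob}. Changing the canonical class by reversing the symplectic orientation of a torus goes back to \cite{MT} and \cite{Sm}. The passage from a complete intersection to a Fano hypersurface is the Cayley trick (compare \cite{KKLL}). The perturbation with which we count curves is modeled on that of Lee and Parker (\cite{LP}).

The construction uses four real dimensions in addition to those of $S_{n}$, so it says nothing about dimension $6$. It also needs a large middle cohomology group, and does not apply to projective spaces.

\section{Construction of the family of curves} \label{curves}

We identify homology and cohomology classes by Poincar\'e duality. Let $\T=\C^{2}/\Z[i]^{2}$, with coordinates $p_{j}=x_{j}+iy_{j}$, and let $\rho(p_{1},p_{2})=(ip_{1},-ip_{2})$. The minimal resolution $Y$ of $\T/\rho$ is a $K3$ surface, on which $2\,dp_{1}\wedge dp_{2}$ induces a holomorphic symplectic form. Its real and imaginary parts
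\begin{equation} \label{forms} \omega=2(dx_{1}\wedge dx_{2}-dy_{1}\wedge dy_{2}),\qquad \omega'=2(dx_{1}\wedge dy_{2}+dy_{1}\wedge dx_{2}) \end{equation}
are symplectic forms on $Y$, with $[\omega]^{2}=[\omega']^{2}=2$ and $[\omega]\cdot[\omega']=0$.

Let $C_{+},C_{-}\subset Y$ be the images of the linear tori
\[ \{y_{1}=\tfrac16,\ x_{2}-y_{2}=\tfrac1{10}\},\qquad \{y_{1}=\tfrac13,\ x_{2}+y_{2}=\tfrac3{10}\}, \]
oriented by $d x_{1}\wedge dx_{2}$. These tori avoid the points with nontrivial stabilizer. Their $\rho$-translates are obtained by changing the signs of both constants, or else lie among the tori
\[ \{x_{1}=\pm\tfrac16,\ x_{2}+y_{2}=\pm\tfrac1{10}\},\qquad \{x_{1}=\pm\tfrac13,\ x_{2}-y_{2}=\pm\tfrac3{10}\} \]
respectively. Hence $C_{+}$ and $C_{-}$ are disjoint, and each is an immersed torus with two transverse double points.

The space $H^{2}(Y,\R)$ is the orthogonal sum of the span of the exceptional curves and of the span of $\omega,\omega',dx_{1}\wedge dy_{1},dx_{2}\wedge dy_{2}$. These four forms have periods $2,\pm2,0,0$ on $C_{\pm}$, so $[C_{\pm}]=[\omega]\pm[\omega']$. In the same way $[\omega]$ is the class of the image of $\{y_{1}=\frac16,\ y_{2}=0\}$, so it is integral. We denote it by $H$; in Section \ref{mono} it will become the restriction of the class of the same name on $Z$.

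The branches of $C_{\pm}$ are complex for the flat complex structure with K\"ahler form $\omega\pm\omega'$, which is tamed by both $\omega$ and $\pm\omega'$. Smoothing the double points in the usual way, we turn $C=C_{+}\cup C_{-}$ into an embedded surface $\Sigma_{1}$ of class $2H$, with two components of genus $3$. It is symplectic for both $\omega$ and $\omega'$, but the two forms induce opposite orientations on the second component.

Let $o=\frac15+\frac{i}{10}$, and consider the annulus
\[ R=\{\tfrac16\leq y_{1}\leq\tfrac13,\ p_{2}=o\}. \]
It embeds in $Y$ and meets $C$ exactly along its boundary. It has a neighborhood $S^{1}\times\Delta$, where $x_{1}$ is the coordinate on $S^{1}$ and $\Delta$ is a thin box around a segment in $(y_{1},x_{2},y_{2})$-space. In this neighborhood $\Sigma_{1}$ is the product of $S^{1}$ with two straight arcs. We regard these as a braid running in the $x_{2}$-direction. Projected to the $(x_{2},y_{2})$-plane it has one crossing, so it is a generator $\sigma$ of the braid group on two strands.

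\begin{df} For $n\geq1$ odd, let $\Sigma_{n}\subset Y$ be the surface obtained from $\Sigma_{1}$ by replacing $S^{1}\times\sigma$ with $S^{1}\times\sigma^{n}$. \end{df}

Since $\omega(\partial_{x_{1}},\cdot)=2\,dx_{2}$, the surface $\Sigma_{n}$ is symplectic for $\omega$. Since $H_{2}(S^{1}\times\Delta)=0$, its class is $2H$.

\begin{lm} \label{group} The group $\pi_{1}(Y\setminus(C\cup R))$ has order at most two. \end{lm}
{\bf Proof:} The coordinate $p_{1}$ induces an elliptic fibration $Y\rightarrow S^{2}$. Its singular fibers lie over the images of $0,\frac12,\frac{1+i}{2}$, and are trees of spheres. The section $p_{2}=0$ is a sphere disjoint from $C\cup R$, and we base all loops along it. The image of $C$ in $S^{2}$ is the graph covered by the lines $x_{1},y_{1}\in\{\pm\frac16,\pm\frac13\}$. The numbers $\frac16,\frac13$ cut $[0,\frac12]$ into three intervals. The complement of the graph consists of six disks $Q_{jk}=Q_{kj}$, where $|x_{1}|$ lies in the $j$-th interval and $|y_{1}|$ in the $k$-th.

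We first study $Y\setminus C$. Over an interior point of an edge, $C$ meets the fiber in one circle, which has connected complement. Thus any loop can be made to pass over the graph only along the section. It follows that $\pi_{1}(Y\setminus C)$ is generated by the images $F_{jk}$ of the fundamental groups of the smooth fibers over the $Q_{jk}$. The groups $F_{11},F_{13},F_{33}$ are trivial, because each of these regions contains a singular fiber. The fiber loops over $Q_{12}$ with directions $1+i$ and $1-i$ slide into $Q_{11}$ and $Q_{13}$ respectively, so $F_{12}$ has order at most two.

Let $F,F'$ be the groups on the two sides of an edge. The fiber loop parallel to the circle of $C$ gives the same element on both sides. A loop crossing the circle once gives two elements that differ by a meridian $\mu$ of $C$, joined to the section by an arc in the fiber. We may use any embedded arc that meets the circle only at its end. Hence $\mu\in\langle F,F'\rangle$ and $F'\subset\langle F,\mu\rangle$. Over a vertex, $C$ consists of two circles, which are parallel or cross twice, and each component of their complement is adjacent to both. So the arc to one circle can be chosen to miss the other, and the same $\mu$ serves for two opposite edges. Consequently each of the four groups at a vertex lies in the subgroup generated by the other three. The vertex $(\frac16,\frac16)$ gives $F_{22}\subset F_{12}$, and then $(\frac16,\frac13)$ gives $F_{23}\subset F_{12}$. Therefore $\pi_{1}(Y\setminus C)=F_{12}$.

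It remains to see that the meridian of $R$ is trivial in $\pi_{1}(Y\setminus(C\cup R))$. A fiber over $Q_{12}$ meets $R$ transversely in the single point $o$, so this meridian is the commutator of the loop with direction $1+i$ and a dual loop. The former still slides into $Q_{11}$, over which there are no points of $R$, and contracts there. \qed

\section{Double covers associated to $\Sigma_{n}$}

Let $\pi:S_{n}\rightarrow Y$ be the double cover branched along $\Sigma_{n}$. It has Euler characteristic $48+8=56$ and signature $-32-4=-36$. We write $H$ also for $\pi^{*}H$, which has square $4$.

\begin{pr} \label{cover} The manifold $S_{n}$ is simply connected, with $b^{+}=9$ and $b^{-}=45$. It has Seiberg-Witten basic classes $K_{+},K_{-}$ such that
\begin{equation} K_{+}-K_{-}=2(n-1)L_{n}, \end{equation}
where $L_{n}$ is a nonzero integral class with $H\cdot L_{n}=0$. \end{pr}
{\bf Proof:} Write $S_{n}=S^{\circ}\cup(S^{1}\times\Delta_{n})$, where the solid torus $\Delta_{n}$ is the double cover of $\Delta$ branched along $\sigma^{n}$. Smoothing a double point only adds a relation to the group of the complement. So by Lemma \ref{group} the complement of $\Sigma_{1}\cup(S^{1}\times\Delta)$ in $Y$ has only one connected double cover, which is simply connected. Thus $S^{\circ}$ is simply connected and independent of $n$, and $S_{n}$ is simply connected as well.

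As $\Sigma_{1}$ is symplectic for $\omega'$, the manifold $S_{1}$ has a symplectic form $\varpi=\pi^{*}\omega'+\epsilon\, d\kappa$ for small $\epsilon>0$ (see \cite{Go}). Here $\kappa$ is a $1$-form vanishing at the ramification points, such that $d\kappa$ is an area form of the appropriate sign on the planes $\ker d\pi$. Such forms can be patched with a partition of unity, so we may assume that on $S^{1}\times\Delta_{1}$ the form $\kappa$ is pulled back from $\Delta_{1}$. There, by Equation \ref{forms},
\begin{equation} \label{moment} \varpi(\partial_{x_{1}},\cdot)=2\,\pi^{*}dy_{2}. \end{equation}

The disk $\Delta\cap\{y_{2}=\frac1{10}\}$ meets each strand of $\sigma$ transversely in one point, so it lifts to an annulus in $\Delta_{1}$. The segment defining $R$ lifts to a core $c$ of both this annulus and $\Delta_{1}$. By Equation \ref{moment}, the torus $L=S^{1}\times c$ is Lagrangian, and so are its push-offs along the annulus. Hence, if $c'$ is a boundary component of the annulus, $S^{1}\times c'$ is a Lagrangian push-off of $L$.

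Filling $\Delta_{n}$ along the slope $c'$ gives the double branched cover of a link in $S^{3}$. This link is obtained from $\sigma^{n}$ by joining the two endpoints with $y_{2}>\frac1{10}$ and the two with $y_{2}<\frac1{10}$, so it is the $(2,n)$ torus knot. Its determinant is $n$, and therefore $c'$ is $n$ times a generator of $H_{1}(\Delta_{n})$.

Lemma \ref{surgery} in the Appendix now gives two symplectic forms on $S_{n}$ whose canonical classes $K_{\pm}$ differ by $2(n-1)L_{n}$, where $L_{n}\neq0$ is the class of the core of $S^{1}\times\Delta_{n}$. Canonical classes are basic by \cite{T1}. Finally $H\cdot L_{n}=0$, because $\pi$ maps the core into $S^{1}\times\Delta$. \qed

\section{Monotone manifolds associated to $\Sigma_{n}$} \label{mono}

By Yau's theorem and hyperk\"ahler rotation, $\omega$ is a K\"ahler form for some complex structure on $Y$. For this structure $H$ is an ample class of square $2$, so it presents $Y$ as a double plane $w^{2}=f(t_{0},t_{1},t_{2})$ branched along a smooth sextic (see \cite{Hu}). We take
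\[ Z=\{w^{2}=f(t_{0},t_{1},t_{2})+z^{6}+u^{3}\}\subset\PP(1,1,1,1,2,3), \]
where $z,u,w$ have weights $1,2,3$. Then $Y$ is cut out transversely in $Z$ by $z=u=0$. Fix a K\"ahler form on $Z$ in the class $H$. By Moser's theorem its restriction to $Y$ is isotopic to $\omega$, so after an isotopy the $\Sigma_{n}$ are symplectic in $Z$. We endow $P=Z\times\PP^{1}$ with the product form of class $H+h$.

Fix $n$, and choose a smooth section of ${\mathcal O}_{Y}(2)$ vanishing transversely along the oriented surface $\Sigma_{n}$. Pull it back to a tubular neighborhood of $Y$ whose fibers are orthogonal to $Y$, and extend it to a smooth section $s$ of ${\mathcal O}_{Z}(2)$. With coordinates $[r_{0}:r_{1}]$ on $\PP^{1}$ and $\epsilon>0$, define
\begin{equation} \label{hyper} M_{n}=\{r_{0}(z^{2}-\epsilon s)+r_{1}u=0\}\subset P,\qquad S=\{z^{2}-\epsilon s=u=0\}\subset Z. \end{equation}

\begin{lm} For $\epsilon$ small, $M_{n}$ and $S$ are cut out transversely and are symplectic, with the orientations given by their equations. \end{lm}
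{\bf Proof:} The condition on a complex-valued equation is that the real and imaginary parts of its differential have positive Poisson bracket. Take a sequence of values $\epsilon\rightarrow0$ and of points on the corresponding hypersurfaces, converging to $p\in P$. It suffices to verify the condition along a subsequence.

The complex hypersurface $r_{0}z^{2}+r_{1}u=0$ is singular exactly along $Y\times\{r_{1}=0\}$, and the claim is clear if $p$ is not in this set. If it is, put $r=r_{1}/r_{0}$. In a local holomorphic trivialization the differential of the equation is
\[ 2z\,dz+r\,du+u\,dr-\epsilon\,ds. \]
Divide by $|z|+|r|+|u|+\epsilon$ and pass to a convergent subsequence. The limit is $\theta-t\,ds_{p}$, where $\theta$ is a complex linear combination of $dz,du,dr$, the number $t$ is nonnegative, and $(\theta,t)\neq(0,0)$. If $t=0$ the bracket is positive. If $t>0$, then $z,r,u=O(\epsilon)$, so $s=(z^{2}+ru)/\epsilon$ tends to zero and $p\in\Sigma_{n}$. Now $\theta$ vanishes on $T_{p}Y$, while $ds_{p}$ vanishes on its symplectic orthogonal. So the bracket is the sum of those of $\theta$ and of $t\,ds_{p}$. The first is nonnegative, and the second is positive because $\Sigma_{n}$ is symplectic.

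The same argument, applied to $z^{2}-\epsilon s$ on the smooth threefold $\{u=0\}$, proves the statement for $S$. \qed

By construction $S$ is the double cover $S_{n}$, and we identify the two. The adjunction formula gives
\begin{equation} \label{adj} c_{1}(M_{n})=H+h,\qquad K_{S_{n}}=H. \end{equation}
Thus $M_{n}$ is monotone, and the symplectic form of $S_{n}$ represents its canonical class. By Equation \ref{hyper}, the projection $M_{n}\rightarrow Z$ is, as a smooth map, the blow-up along $S_{n}$. The exceptional divisor $E=S_{n}\times\PP^{1}$ is symplectic, with the product form, and has class $2H-h$. For $v\in H_{2}(S_{n})$ we write $\tau(v)=v\times[\PP^{1}]$. Then
\begin{equation} \label{blow} H_{4}(M_{n},\Z)=H_{4}(Z,\Z)\oplus\tau(H_{2}(S_{n},\Z)),\qquad \tau(v)\cdot\tau(v')=-v\cdot v'. \end{equation}

\begin{pr} \label{diffeo} There is a diffeomorphism $M_{n}\rightarrow X$ preserving $H$, $h$ and the Chern classes. \end{pr}
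{\bf Proof:} We use the following case of \cite[Theorem 5]{Kr}. Fix a stable vector bundle over a simply connected space $B$. Suppose that two closed $8$-manifolds have $4$-connected maps to $B$, covered by maps of their stable normal bundles, and are bordant with these structures. Suppose also that they have the same Euler characteristic, and that one of them has a connected summand $S^{4}\times S^{4}$ mapping trivially to $B$. Then they are diffeomorphic, compatibly with the maps to $B$ up to homotopy.

We take $B=P$. The manifolds $M_{n}$ and $X$ are zero sets of sections of the same line bundle, and a generic homotopy of sections provides the bordism. Their Chern classes are restrictions of the same classes on $P$; in particular their Euler characteristics agree. The inclusion of $X$ is $4$-connected by the Lefschetz theorem.

The circle bundle of ${\mathcal O}_{Z}(1)$ is the link of an isolated hypersurface singularity in $\C^{6}$, hence is $3$-connected. So $Z$ is simply connected, $H^{2}(Z,\Z)=\Z H$ and $H_{3}(Z)=0$. Since $S_{n}$ is simply connected, the blow-up $M_{n}$ is simply connected, has $H_{3}=0$, and has $H,h$ as a basis of $H^{2}$. The class $H$ is primitive on $S_{n}$: it is characteristic of square $4$, and if $H=2v$ the intersection form would be even with $v^{2}=1$. By Equation \ref{blow}, $H_{4}(M_{n})$ therefore maps onto $H_{4}(P)=H_{4}(Z)\oplus H_{2}(Z)$. Hence $M_{n}\rightarrow P$ is $4$-connected.

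The kernel of this map on $H_{4}$ contains $\tau(H^{\perp})$. The lattice $H^{\perp}\subset H_{2}(S_{n})$ is even, of signature $(8,45)$, with cyclic discriminant group, so it contains a hyperbolic plane (\cite[Corollary 1.13.5]{Ni}). By the relative Hurewicz theorem and the Whitney trick, a hyperbolic basis is represented by two embedded $4$-spheres that meet once and are nullhomotopic in $P$. Their normal bundles are stably trivial with Euler number zero, hence trivial. This gives the summand $S^{4}\times S^{4}$. \qed

\section{Infinitely many inequivalent forms}

We use the invariants $GW_{g,\beta}(\gamma_{1},\ldots,\gamma_{q})$ of \cite{RT2}, with no condition on the complex structure of the domain. For a monotone manifold they count, with signs, the solutions of $\dbar_{J}\phi=\nu$ of genus $g$ and class $\beta$ whose $i$-th marked point maps to a cycle representing $\gamma_{i}$. Here $J$ is tame, and the inhomogeneous term $\nu$ depends on a point of the target and a point of the universal curve over $\overline{\mathcal M}_{g,q}$. By compactness and the implicit function theorem, we may use any pair $(J,\nu)$ for which all stable solutions meeting the cycles are regular and have smooth domain without automorphisms. These numbers agree with the virtual invariants, so they are preserved by arbitrary deformations of the symplectic form (\cite{HS}, \cite{Hi}).

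We cannot compute all these invariants for $M_{n}$, and we do not know how a diffeomorphism acts on the splitting in Equation \ref{blow}. So, in the spirit of \cite{V}, we extract a single integer. Put
\[ V=\{\gamma\in H^{4}(M_{n},\Q)\ |\ \gamma\cdot H^{2}=0\}, \]
and let $\beta_{a,q}\in H_{2}(M_{n})$ be the class on which $H$ and $h$ take the values $a$ and $q$. For $a=1,2$ define a linear function on the polynomial ring ${\rm Sym}\,V$ by
\begin{equation} G_{a}(\gamma_{1}\cdots\gamma_{q})=GW_{a+1,\beta_{a,q}}(\gamma_{1},\ldots,\gamma_{q}). \end{equation}

\begin{df} We call $\lambda\in V^{*}$ an {\em exponent} of $G_{a}$ if there are $\Phi\in{\rm Sym}\,V$ and $c\neq0$ such that $G_{a}(\Phi\Psi)=c\,\Psi(\lambda)$ for all $\Psi\in{\rm Sym}\,V$. Let ${\mathcal E}$ be the set of the exponents of $G_{1}$ and of $G_{2}$. Let $\delta(M_{n})$ be the largest integer $d$ such that two distinct elements of ${\mathcal E}\cup({\mathcal E}+{\mathcal E})$ differ by $d$ times a functional which is integer-valued on the integral classes in $V$; it is $0$ if there is no such pair. \end{df}

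\begin{lm} \label{inv} The number $\delta(M_{n})$ is finite. If $M_{n}$ and $M_{n'}$ are deformation equivalent, then $\delta(M_{n})=\delta(M_{n'})$. \end{lm}
{\bf Proof:} Let $I$ be the ideal of those $\Phi$ with $G_{a}(\Phi\Psi)=0$ for all $\Psi$. If $\lambda$ and $\Phi$ are as in the definition, the annihilator of $\Phi$ in $({\rm Sym}\,V)/I$ is the maximal ideal of $\lambda$. A Noetherian module has finitely many associated primes, so ${\mathcal E}$ is finite, and so is $\delta(M_{n})$.

A deformation equivalence preserves the orientation, and hence the form $(xH+yh)^{4}=x^{3}(x+8y)$ on $H^{2}$. So it preserves the linear functions $x$ and $x+8y$ up to scalars. The scalars equal $1$, because $c_{1}=H+h$ is preserved. Thus it preserves $H$ and $h$, and with them $V$ and $G_{a}$. \qed

Write $S=S_{n}$, and fix a generic compatible almost complex structure $J_{S}$ on $S$. The {\it degree} of a class in $S$ is its product with $H$. By Equation \ref{adj} and the index formula, a simple $J_{S}$-holomorphic curve of degree $d\geq1$ has genus at least $d+1$. In particular:
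\begin{quote} $(*)$ a $J_{S}$-holomorphic map from a connected nodal curve of genus at most $3$ has at most one nonconstant component. \end{quote}
Let $A$ be a class of degree $a\in\{1,2\}$ with $A^{2}=a$; it is necessarily primitive. By adjunction, an irreducible curve in the class $A$ is embedded and has genus $a+1$. These curves are regular of index zero, and by $(*)$ and Gromov compactness there are finitely many. Let $N(A)$ be their signed count.

By Equation \ref{blow}, each $\gamma\in V$ is uniquely of the form $\tau(v)+\gamma_{0}$, with $\gamma_{0}\in H^{4}(Z,\Q)$ and $\gamma_{0}\cdot H^{2}=0$. For any $A\in H_{2}(S,\Z)$ we set $\lambda_{A}(\gamma)=v\cdot A$. This functional is integer-valued on integral classes, and is nonzero if $A\neq 0$.

\begin{pr} \label{expo} If $A$ has degree $a\in\{1,2\}$, $A^{2}=a$ and $N(A)\neq0$, then $\lambda_{A}$ is an exponent of $G_{a}$. \end{pr}
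{\bf Proof:} Put $g=a+1$.

{\it Step 1: the choice of $\Phi$.} Let ${\mathcal K}$ be the set of irreducible $J_{S}$-holomorphic curves of degree at most $a$ and geometric genus at most $g$ whose class is not $A$. By $(*)$, a limit of such curves of class $B$ is an irreducible curve of class $B$ or $B/2$. So ${\mathcal K}$ is compact in the Hausdorff metric. As $A$ is primitive, the class of a curve $D\in{\mathcal K}$ is not proportional to $A$, and some integral class is orthogonal to $D$ but not to $A$. By the exact sequence $H_{2}(S\setminus D)\rightarrow H_{2}(S)\rightarrow H^{2}(D)=\Z$, it is represented by a closed oriented surface disjoint from $D$.

By compactness there is a nonempty finite list of surfaces, each having nonzero intersection number with $A$, such that every $D\in{\mathcal K}$ misses one of them. Replace each by eleven small perturbations of itself, so that every $D\in{\mathcal K}$ misses at least eleven of the resulting surfaces $T_{1},\ldots,T_{l}$. Set $\Phi=\tau([T_{1}])\cdots\tau([T_{l}])$.

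A class $\gamma_{0}$ as above vanishes on $[S]=4H^{2}$, so a multiple of it is represented by a cycle in $Z\setminus S=M_{n}\setminus E$. We will show that $G_{a}(\Phi\,\gamma_{l+1}\cdots\gamma_{q})=0$ if each $\gamma_{i}$ is either of this type or of the form $\tau([T_{i}])$, and at least one is of the first type. We will also show that
\begin{equation} \label{formula} G_{a}(\tau([T_{1}])\cdots\tau([T_{q}]))=(-1)^{a}N(A)\prod_{i=1}^{q}(T_{i}\cdot A) \end{equation}
for any further surfaces $T_{l+1},\ldots,T_{q}$. By multilinearity these two statements prove the proposition. We represent $\tau([T_{i}])$ by $T_{i}\times\PP^{1}$, with the $T_{i}$ in general position; in particular no point lies on three of them.

{\it Step 2: all the curves lie in $E$.} Let $\Lambda={\mathcal O}_{Z}(2)|_{S}$. The total space ${\mathcal N}$ of the normal bundle $\Lambda\boxtimes{\mathcal O}(-1)$ of $E$ is the blow-up of the zero section of $\Lambda\oplus\Lambda$. A unitary connection on $\Lambda$ lifts $J_{S}$ to an almost complex structure on ${\mathcal N}$, for which the projection to $S$ is holomorphic. Transplant it to a small tubular neighborhood of $E$, where it is tame, and extend it to a tame $J$ on $M_{n}$.

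Let $\phi$ be a stable $J$-holomorphic map of genus $g$ and class $\beta_{a,q}$ meeting our cycles. Consider a nonconstant component not contained in $E$, of class $\beta_{a',q'}$. Its area $a'+q'$ is at least $1$, and its intersection number with $E$ satisfies
\[ 0\leq 2a'-q'\leq3a'-1. \]
Hence $a'\geq1$. Components in $E$ have nonnegative degree. So the components not contained in $E$ meet it in at most five points altogether.

By $(*)$, at most one component in $E$ has nonconstant projection to $S$. Let $D$ be its image in $S$, or the empty set if there is none. As the domain is connected and $a>0$, the projection to $S$ of $({\rm im}\,\phi)\cap E$ consists of $D$ and at most five further points. It must meet all the $T_{i}$, and five points lie on at most ten of them. Therefore $D$ is neither empty nor in ${\mathcal K}$, so it has class $A$. It accounts for the whole degree, and thus $\phi$ maps into $E$. This proves the vanishing statement.

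The curve $D$ also accounts for the whole genus. So the domain of $\phi$ is $D$ with trees of spheres attached, and it stabilizes to $(D,{\bf x})$, where ${\bf x}=(x_{1},\ldots,x_{q})$ and $x_{i}\in D\cap T_{i}$. For generic $T_{i}$ there are finitely many such pairs, each has distinct points $x_{i}$, and no two are isomorphic as marked curves. They have no automorphisms, since $q\geq11>2g+2$.

{\it Step 3: the perturbation.} Fix one pair $(D,{\bf x})$, and regard ${\bf x}$ also as a divisor. Over $D$ the bundle $\Lambda$ is holomorphic of degree $2a=2g-2$. Then $\Lambda^{-1}\otimes K_{D}({\bf x})$ has degree $q\geq2g$, so it has two sections without common zeros. They define a surjection $\Lambda\oplus\Lambda\rightarrow K_{D}({\bf x})$, and composing with the blow-down we get a holomorphic map
\[ W:{\mathcal N}|_{D}\longrightarrow K_{D}({\bf x}). \]
On each fiber $W$ is the pull-back of a nonzero linear function on $\C^{2}$. It has a single critical point, near which it is the product of a coordinate on the exceptional curve and a linear normal coordinate. These points form a holomorphic section $\phi_{0}$ of $D\times\PP^{1}$, the graph of a map of degree $q$. Thus $\phi_{0}$ has class $\beta_{a,q}$.

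Choose a Hermitian metric on the vertical tangent bundle, and a function $\chi\geq0$ on $D$, not identically zero, that vanishes near ${\bf x}$. In a local coordinate $\zeta$ on $D\setminus{\bf x}$ write $W=\psi\,d\zeta$, and let $\nabla\psi$ be the vertical vector with $\langle\xi,\nabla\psi\rangle=d\psi(\xi)$ for all vertical $\xi$. The expression
\[ \nu=\chi\,\nabla\psi\otimes d\bar\zeta \]
does not depend on the coordinate. Do this for every pair $(D,{\bf x})$. As the pairs are distinct points of ${\mathcal M}_{g,q}$, the results extend to a single inhomogeneous term $\nu$, which near $E$ is tangent to the fibers of ${\mathcal N}\rightarrow S$.

For small $t>0$, by compactness and Step 2, every stable $(J,t\nu)$-map meeting the cycles lies close to $E$. Its projection to $S$ is then $J_{S}$-holomorphic of class $A$, so its domain again stabilizes to one of the $(D,{\bf x})$. The principal component is a section $\phi$ of ${\mathcal N}|_{D}$ with $\dbar\phi=t\nu(\phi)$. The other components are holomorphic spheres in fibers, and the nonconstant ones lie in $E$. Hence $\phi(x_{i})\in E$ for all $i$, whether or not the $i$-th marked point is on the principal component. So $W(\phi)$ has no poles, and is a smooth $(1,0)$-form on $D$. By Stokes' theorem
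\begin{equation} \label{stokes} 0=\int_{D}\dbar(W(\phi))=t\int_{D}\chi\,|\nabla\psi|^{2}\,d\bar\zeta\wedge d\zeta. \end{equation}
Thus $\phi=\phi_{0}$ where $\chi>0$. Then $\phi$ is holomorphic, and equals $\phi_{0}$ everywhere. No area is left for nonconstant spheres, and constant ones would be unstable because the $x_{i}$ are distinct. So each pair $(D,{\bf x})$ gives exactly one solution, namely $\phi_{0}$.

{\it Step 4: regularity and signs.} The linearized problem at $\phi_{0}$ is triangular with respect to the projection to $S$. Its quotient part is the linearized problem for $(D,{\bf x})$ in $S$ with the constraints $T_{i}$. This is invertible, and its sign is that of $D$ times the product of the local intersection numbers at the $x_{i}$.

The vertical part acts on the sections $\xi=(\xi_{1},\xi_{2})$ of $\phi_{0}^{*}T\PP^{1}\oplus\phi_{0}^{*}(\Lambda\boxtimes{\mathcal O}(-1))$ with $\xi_{2}(x_{i})=0$ for all $i$. The summands have degrees $2q$ and $2a-q$, so the index is zero. The operator is $\dbar-t\chi{\mathcal B}$, where ${\mathcal B}$ is the antilinear map obtained from the metric and the Hessian of $W$, which pairs the two summands nondegenerately into $K_{D}({\bf x})$. If $\xi$ is in the kernel, ${\rm Hess}(\xi,\xi)$ has no poles, and Stokes' theorem gives $\int\chi|{\mathcal B}\xi|^{2}=0$ as in Equation \ref{stokes}. So $\xi$ is holomorphic and vanishes on an open set. Hence the operator is invertible for every $t>0$.

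At $t=0$ the operator is complex linear, with kernel $H^{0}(\phi_{0}^{*}T\PP^{1})$ of complex dimension $2q-a$. If $\xi$ lies in this kernel and $\chi{\mathcal B}\xi=\dbar\xi'$, with $\xi'$ in the domain of the operator, then Stokes' theorem for ${\rm Hess}(\xi,\xi')$ shows that $\xi=0$. So $\chi{\mathcal B}$ induces an antilinear isomorphism from the kernel to the cokernel, and the sign for $t>0$ is $(-1)^{2q-a}=(-1)^{a}$. Summing over the pairs $(D,{\bf x})$ gives Equation \ref{formula}. \qed

\begin{thr} \label{grow} For every odd $n\geq3$ we have $\delta(M_{n})\geq n-1$. \end{thr}
{\bf Proof:} We apply Taubes' theorem (\cite{T2}) to $S_{n}$, with the symplectic form induced by $Z$. It says that if $2A-H$ is a basic class, then the Gromov invariant $Gr(A)$ is nonzero. In that case either $A=0$ or $A$ has positive degree.

Let $K_{\pm}$ be as in Proposition \ref{cover}, and put $A_{\pm}=\frac12(H+K_{\pm})$. Then $A_{+}-A_{-}=(n-1)L_{n}$, so the $A_{\pm}$ are distinct and have the same degree, which must therefore be positive. The same holds for $H-A_{\pm}$, because the classes $-K_{\pm}$ are also basic. As $H^{2}=4$, after changing the signs of $K_{\pm}$ and $L_{n}$ if necessary, the degree $a$ of $A_{\pm}$ is $1$ or $2$. The $K_{\pm}$ are canonical classes of symplectic forms, so $K_{\pm}^{2}=H^{2}$, that is $A_{\pm}^{2}=a$.

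For a class $A$ with $A^{2}=H\cdot A$, the invariant $Gr(A)$ counts disjoint unions of embedded curves of index zero. Multiple covers enter only for tori of square zero, and there are none, since the canonical class is positive on every curve. Thus $Gr(A)=N(A)$ in degree one, and in degree two
\[ Gr(A)=N(A)+\sum N(B)N(B'), \]
where the sum is over unordered pairs of classes of degree one and square one with $B+B'=A$. By Proposition \ref{expo}, both $\lambda_{A_{+}}$ and $\lambda_{A_{-}}$ lie in ${\mathcal E}\cup({\mathcal E}+{\mathcal E})$. Their difference is $(n-1)\lambda_{L_{n}}\neq0$. \qed

By Lemma \ref{inv} and Theorem \ref{grow}, each deformation class contains only finitely many of the $M_{n}$. With Equation \ref{adj} and Proposition \ref{diffeo}, this gives the family of Theorem \ref{main} for $m=0$.

For $m\geq1$, give $M_{n}\times\PP^{m}$ the monotone product form, and let $e$ be the hyperplane class of $\PP^{m}$. Suppose that infinitely many of these manifolds are deformation equivalent. The top power of $xH+yh+ze$ is a nonzero multiple of $x^{3}(x+8y)z^{m}$, and only finitely many linear maps preserve both this form and $c_{1}$. After composing equivalences, infinitely many of the manifolds are therefore related by equivalences preserving $H$, $h$ and $e$. These preserve $V$, which is the annihilator in $H^{4}$ of $H^{2}e^{m}$ and of the monomials in $H,h,e$ of the same degree not divisible by $e^{m}$. With $k=m+1-a$, they also preserve the function
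\[ G_{a}'(\gamma_{1}\cdots\gamma_{q})=GW_{a+1,(\beta_{a,q+k},m)}(\gamma_{1},\ldots,\gamma_{q},EHe^{m},\ldots,EHe^{m}), \]
where the last insertion is repeated $k$ times. Note that $EH=\tau(H)$.

Repeat the proof of Proposition \ref{expo} with the product almost complex structure, adding to $t\nu$ a generic inhomogeneous term for the factor $\PP^{m}$. Steps 2--4 apply to the projection of a solution to $M_{n}$, and determine this projection and the marked domain $(D,{\bf x})$. What remains is the count of perturbed maps of degree $m$ from this fixed domain to $\PP^{m}$, with $k$ point constraints. It equals $(m+1)^{a+1}$, by the composition law of \cite{RT1}. Hence Equation \ref{formula} holds for $G_{a}'$ with the additional nonzero factor $a^{k}(m+1)^{a+1}$, and the vanishing statement is unchanged. So the number $\delta$ defined from $G_{1}'$ and $G_{2}'$ is finite, is the same for infinitely many $n$, and is at least $n-1$. This is a contradiction.

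Finally, a monotone form which is K\"ahler makes the manifold a Fano variety, and by \cite{KMM} and Moser's theorem there are only finitely many of these up to symplectomorphism. This completes the proof of Theorem \ref{main}.

\section{Appendix}

We prove here the lemma used in Proposition \ref{cover}. It is a version of the symplectic logarithmic transformation, performed with both orientations of the torus.

\begin{lm} \label{surgery} Let $L$ be a Lagrangian torus in a closed symplectic $4$-manifold $(S,\varpi)$, and let $S^{\circ}$ be the complement of a tubular neighborhood of $L$. Assume $H_{1}(S^{\circ},\R)=0$. Let $S'=S^{\circ}\cup(T^{2}\times D^{2})$ be a filling such that the Lagrangian push-off of $L$ is homologous in $T^{2}\times D^{2}$ to $n\geq1$ times the core $L'$. Then $[L']\neq0$ in $H_{2}(S',\R)$, and $S'$ has two symplectic forms, inducing the given orientation, whose canonical classes differ by $2(n-1)[L']$. \end{lm}
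{\bf Proof:} Near $L$ we can write $\varpi=d\theta_{1}\wedge dy_{1}+d\theta_{2}\wedge dy_{2}$, with $\theta\in\R^{2}/\Z^{2}$ and $y=y_{1}+iy_{2}$ in a disk. In the coordinates $(\theta,\frac{1}{2\pi}\arg y)$ on $\partial S^{\circ}$, the new meridian is a primitive vector $(k,n)$ with $k\in\Z^{2}$. So the new piece is the quotient of $T^{2}\times D^{2}$ by the free $\Z_{n}$-action $(\vartheta,w)\mapsto(\vartheta-k/n,e^{2\pi i/n}w)$, attached by
\[ y=w^{n},\qquad\theta=\vartheta+\tfrac{k}{2\pi}\arg w. \]
Put $\zeta=\vartheta_{1}-i\vartheta_{2}$. Near the boundary $\varpi={\rm Re}(nw^{n-1}d\zeta\wedge dw)+\alpha$, where $\alpha$ is an invariant $2$-form in the variable $w$ alone. Cutting off $\alpha$ so that it vanishes near $w=0$, we extend $\varpi$ to a closed form $\varpi_{0}$ on $S'$. The term $\alpha$ does not contribute to $\varpi_{0}^{2}$, so $\varpi_{0}$ is symplectic away from $L'$.

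The hypothesis implies that $H^{2}(S^{\circ},\R)\rightarrow H^{2}(\partial S^{\circ},\R)$ is onto. Hence the flat K\"ahler form $\frac i2(d\zeta\wedge d\bar\zeta+dw\wedge d\bar w)$ of the new piece extends to a closed form $\eta$ on $S'$. In particular $[L']\neq0$. Near $L'$, the forms $\varpi_{0}$ and $\eta$ are self-dual and orthogonal for the flat metric. It follows that $\varpi_{\pm}=\varpi_{0}\pm\epsilon\eta$ are symplectic on all of $S'$ for small $\epsilon>0$.

Outside a small neighborhood of $L'$, the segment from $\varpi_{+}$ to $\varpi_{-}$ consists of nondegenerate forms. So the canonical classes differ by a multiple of $[L']$, which can be computed on a normal disk. The directions of $\varpi_{+}$ and $\varpi_{-}$ map this disk into opposite hemispheres of the unit sphere of constant self-dual forms. Together with the segment over the boundary, they form a map $S^{2}\rightarrow S^{2}$. Its degree is $\pm(n-1)$, because $\varpi_{0}$ winds $n-1$ times around the equator. The canonical bundle is, up to sign, the pull-back of $TS^{2}$, so the multiple is $\pm2(n-1)$. \qed

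\end{document}
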